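\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Tu{\mathbb{T}^1}
\newcommand\cT{\mathcal{T}}
\newcommand\cM{\mathcal{M}}
\newcommand\cO{\mathcal{O}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cF{\mathcal{F}}
\newcommand\hT{\widehat{\mathcal{T}}}
\newcommand\hM{\widehat{\mathcal{M}}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\sech{sech}
\DeclareMathOperator\osc{osc}
\DeclareMathOperator\supp{supp}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{rmrk}{Remark}[section]
\newtheorem{lmm}{Lemma}[section]
\newtheorem{prpstn}{Proposition}[section]

\title{Uniform observability and stabilization for the cubic Schr\"odinger equation on an interval}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
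\maketitle

\begin{abstract}
We determine how observability and stabilization of the one-dimensional cubic Schr\"odinger equation depend on the $L^2$ size of the solution. In the defocusing case they do not depend on it. Every nonzero bounded damping gives exponential decay in $L^2$ with constants independent of the data, and every set of positive measure observes all solutions in any time $T$, at cost $e^{C/T}$ for an interval. In the focusing case, for solutions of norm $R$, the cost is $e^{C(1/T+R^2)}$ and the damping needs a time $e^{CR^2}$ to act. These orders are optimal. The proofs use the Lax pair in place of compactness arguments and Carleman estimates.
\end{abstract}

{\bf AMS subject classifications.} 93B07, 93D15, 35Q55, 37K10

\tableofcontents

\section*{Introduction}
This article deals with large solutions of the damped cubic Schr\"odinger equation on $\Tu=\R/2\pi\Z$,
\begin{equation}\label{damped}
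\left\{\begin{array}{rcl}
i\partial_tu+\partial_x^2u+ia^2u&=&\lambda|u|^2u+g\quad\text{on }[0,+\infty[\times\Tu\\
u(0)&=&u_0\in L^2(\Tu).
\end{array}\right.
\end{equation}
Here $\lambda\neq0$ is real, $a\in L^\infty(\Tu)$ is real valued and $g\in L^2_{loc}([0,+\infty[,L^2)$. Writing $\|\cdot\|$ for the norm of $L^2(\Tu)$, we have
\begin{equation}\label{mass}
\frac{d}{dt}\|u\|^2=-2\|au\|^2+2\im\int_{\Tu}g\bar u .
\end{equation}

Suppose that $g=0$ and that $a^2$ has a positive lower bound on an interval. C.~Laurent \cite{L} proved, for both signs of $\lambda$, that $\|u(t)\|\le Ce^{-\gamma t}\|u_0\|$ on each ball $\|u_0\|\le R_0$. His proof is by contradiction, and he left open whether $C$ and $\gamma$ can be taken independent of $R_0$. For $\lambda>0$ and smooth $a$, K.~Le Balc'h and J.~Martin \cite{LM} obtained uniform decay of the $H^1$ energy, in dimensions up to three. They list the estimate in $L^2(\Tu)$ among their open questions.

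We settle the question for both signs. In the defocusing case the answer is positive, under the weakest possible assumption on the damping.

\begin{thrm}\label{thdef}
Let $\lambda>0$ and assume that $a$ is not zero almost everywhere. There exist $C,\gamma>0$ such that every solution of \eqref{damped} satisfies
$$\|u(t)\|\le Ce^{-\gamma t}\|u_0\|+C\int_0^te^{-\gamma(t-s)}\|g(s)\|\,ds,\qquad t\ge0 .$$
\end{thrm}

In particular, a bounded force of any size gives an absorbing ball in $L^2$. In the focusing case the answer is negative, and we find the true time scale.

\begin{thrm}\label{thfoc}
Let $\lambda<0$ and $g=0$.
\begin{enumerate}
\item[(i)] If $a$ is not zero almost everywhere, then for every $R_0$ there is $\gamma>0$ such that $\|u(t)\|\le2e^{-\gamma t}\|u_0\|$ whenever $\|u_0\|\le R_0$. If $a^2$ has a positive lower bound on an interval, one can take $\gamma=e^{-C(1+R_0^2)}$.
\item[(ii)] If $a$ vanishes on an interval, there is $c>0$ such that, for every large $R_0$, some solution with $\|u_0\|\le R_0$ satisfies
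$$\|u(t)\|\ge R_0-e^{-cR_0^2}\qquad\text{for }0\le t\le e^{cR_0^2}.$$
\end{enumerate}
\end{thrm}

Thus, for a focusing equation and a damping which is bounded below on one interval and vanishes on another, one may keep a fixed small rate $\gamma$, but the best prefactor $C(R_0)$ then satisfies $\log\log C(R_0)\asymp R_0^2$ as $R_0\to\infty$.

The decay estimates come from an observability inequality for
\begin{equation}\label{nls}
i\partial_tu+\partial_x^2u=\lambda|u|^2u+f\quad\text{on }[0,T]\times\Tu,\qquad f\in L^2([0,T],L^2).
\end{equation}
For a measurable set $E\subset\Tu$, $0<T\le1$ and $0<R\le\infty$, let $K(E,T,R)$ be the best constant in
\begin{equation}\label{obs}
\max_{[0,T]}\|u(t)\|\le K\left(\|u\|_{L^2([0,T]\times E)}+\|f\|_{L^1([0,T],L^2)}\right)
\end{equation}
among the solutions of \eqref{nls} with $\max_{[0,T]}\|u(t)\|\le R$.

\begin{thrm}\label{thobs}
Assume $|E|>0$. The constants $c,C>0$ below depend only on $E$ and $\lambda$.
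\begin{enumerate}
\item[(i)] $K(E,T,R)$ is finite for $R<\infty$. If $\lambda>0$, then $K(E,T,\infty)$ is finite.
\item[(ii)] If $E$ contains an interval, then
$$K(E,T,\infty)\le e^{C/T}\ \text{ if }\lambda>0,\qquad K(E,T,R)\le e^{C(1/T+R^2)}\ \text{ if }\lambda<0.$$
\item[(iii)] If $\Tu\setminus E$ contains an interval, then for every $R>0$, and already for $f=0$,
$$K(E,T,R)\ge ce^{c/T}\ \text{ if }\lambda>0,\qquad K(E,T,R)\ge ce^{c(1/T+R^2)}\ \text{ if }\lambda<0.$$
\end{enumerate}
\end{thrm}

Large defocusing solutions are in fact the easiest to observe: once the norm exceeds $C/T$, inequality \eqref{obs} holds with $K=CT^{-1/2}$. One can take advantage of this with a gain that increases with the norm.

\begin{thrm}\label{thuniv}
Let $\lambda$ and $a$ be as in Theorem \ref{thdef}. There exist $C,\gamma>0$ such that every solution of
$$i\partial_tu+\partial_x^2u+i\big(1+\|u\|^{1/2}\big)a^2u=\lambda|u|^2u$$
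satisfies $\|u(t)\|\le Ct^{-2}e^{-\gamma t}$ for all $t>0$, whatever its initial value in $L^2$.
\end{thrm}

As in \cite{L}, odd or even extension carries Theorem \ref{thdef} and the upper bounds of Theorems \ref{thfoc} and \ref{thobs} to $]0,\pi[$ with Dirichlet or Neumann conditions. Our proofs use integrability, and they do not treat other powers or higher dimensions.

For the linear equation, the cost $e^{C/T}$ and its optimality are known, see L.~Miller \cite{Mi} and G.~Tenenbaum and M.~Tucsnak \cite{TT}. So is observability from measurable sets, see N.~Burq and M.~Zworski \cite{BZ}. For the nonlinear equation, L.~Rosier and B.-Y.~Zhang \cite{RZ} stabilized small solutions. The results on bounded sets go back to B.~Dehman, P.~G\'erard and G.~Lebeau \cite{DGL}, and have been developed in \cite{L} and by C.~Loyola \cite{Lo}, among others. They rest on compactness and unique continuation from open sets. The Carleman estimate of \cite{LM} is quantitative, but it requires the defocusing sign and works at the level of the energy. To our knowledge, no estimate uniform in the size of the data was known in $L^2$, and the case of a measurable set is new even on bounded sets of large data.

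We now outline the proofs. The multiplier used in \cite{L} to propagate compactness is of the form $\varphi(x)D^{-1}$. For large solutions, the error it produces on the cubic term is no longer of lower order. We replace $D^{-1}\bar u$ by the periodic solution $\phi$ of the Riccati equation
$$\partial_x\phi=\bar u-2\kappa\phi-\sigma u\phi^2,\qquad \sigma=\operatorname{sign}\lambda ,$$
written here for $\lambda=\pm2$. It is classical that $p=u\phi$ is a conserved density \cite{ZS,FT}. Closely related conservation laws were used by B.~Harrop-Griffiths, R.~Killip and M.~Vi\c{s}an \cite{HKV} to prove local smoothing on the line. Our starting point is that the flux of $\im p$ equals $2|u|^2-\sigma\re p^2$, up to terms linear in $p$, and that for $\sigma=1$ one has $|\phi|<1$ \emph{whatever the size of $u$}. The main part of the flux then lies between $|u|^2$ and $3|u|^2$, and the other terms are of lower order for large solutions. Varying $\kappa$, we also find that the time integral of $|u|^2$, plus a constant, is a Muckenhoupt $A_1$ weight. This is what allows measurable sets.

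For the remaining solutions, we show that $\phi$ is small if the observation is small. We use that an entry of the monodromy matrix is entire in the spectral parameter $z$ and evolves almost like $e^{4iz^2t}$. The incompatibility of these two properties is the idea behind the unique continuation theorem of B.-Y.~Zhang \cite{Z}, which we make quantitative. Finally, Theorem \ref{thfoc}(ii) is proved by following a narrow soliton. There we use the B\"acklund transformation at the $L^2$ level, as T.~Mizumachi and D.~Pelinovsky \cite{MP} did for the undamped equation on the line.

\bigskip
\textbf{Notation} Multiplying $u$ by a constant, we assume $\lambda=2\sigma$ with $\sigma=\pm1$. The norm of $L^q(\Tu)$ is $\|\cdot\|_q$, and functions on $\Tu$ are viewed as periodic functions on $\R$. We set $k_\mu(y)=\mu e^{-\mu y}\mathbf 1_{y>0}$. In Sections \ref{sZS} to \ref{ssmall}, constants without a subscript are absolute.

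Solutions are those of \cite{B} and \cite[Theorem 2.1]{L}. They are global, unique in the Bourgain space $X^{0,b}_T\subset C([0,T],L^2)\cap L^4([0,T]\times\Tu)$, and depend on $u_0\in L^2$ and on the source in $L^2([0,T],L^2)$ in a Lipschitz way on bounded sets. Solutions of \eqref{nls} with smooth data and source are smooth. Hence every solution of \eqref{nls} is a limit in $C([0,T],L^2)$ of smooth ones, with convergent sources.

\section{Some properties of the Zakharov--Shabat system}\label{sZS}
Let $u$ be a smooth solution of \eqref{nls} and $h=-if$. For $z\in\mathbb C$, set
$$U=\begin{pmatrix}-iz&u\\ \sigma\bar u&iz\end{pmatrix},\qquad
V=\begin{pmatrix}-2iz^2-i\sigma|u|^2&2zu+i\partial_xu\\ \sigma(2z\bar u-i\partial_x\bar u)&2iz^2+i\sigma|u|^2\end{pmatrix}.$$
A direct computation gives
\begin{equation}\label{zc}
\partial_tU-\partial_xV+[U,V]=\cF:=\begin{pmatrix}0&h\\ \sigma\bar h&0\end{pmatrix}.
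\end{equation}
Define $\cT(x,y)$ by $\partial_x\cT=U\cT$, $\cT(y,y)=I$, and let $\cM(x)=\cT(x+2\pi,x)$ be the monodromy matrix. These matrices are entire in $z$. They are defined for every potential $u\in L^1(\Tu)$ and depend continuously on it. The form of $U$ gives
\begin{equation}\label{sym}
\det\cT=1,\qquad\cT_{12}(z)=\sigma\overline{\cT_{21}(\bar z)}.
\end{equation}
For $0\le x-y\le2\pi$, the Gronwall lemma and the Duhamel formula give
\begin{equation}\label{growth}
|\cT|\le e^{2\pi|z|+\|u\|_1},\qquad|\cT_{21}|\le\|u\|_1\,e^{2\pi|z|+\|u\|_1}.
\end{equation}
The columns of $\hT(x,y)=e^{iz(x-y)}\cT(x,y)$ solve
\begin{equation}\label{jost}
\psi_1'=u\psi_2,\qquad\psi_2'=\sigma\bar u\psi_1+2iz\psi_2 ,
\end{equation}
and every solution of this system satisfies
\begin{equation}\label{monot}
\big(|\psi_1|^2-\sigma|\psi_2|^2\big)'=4\sigma(\im z)|\psi_2|^2 .
\end{equation}

\begin{lmm}\label{lmono}
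We have $\partial_x\cM=[U,\cM]$ and
\begin{equation}\label{Mt}
\partial_t\cM(x)=[V(x),\cM(x)]+\int_x^{x+2\pi}\cT(x+2\pi,y)\cF(y)\cT(y,x)\,dy .
\end{equation}
The trace of $\cM$ does not depend on $x$, and
\begin{equation}\label{trace}
\frac d{dt}\tr\cM=\int_{\Tu}\big(h\cM_{21}+\sigma\bar h\cM_{12}\big)\,dx .
\end{equation}
Integrated in time, \eqref{trace} holds for all $L^2$ solutions of \eqref{nls}.
\end{lmm}
\begin{proof}
The first identity follows from the periodicity of $U$. By \eqref{zc}, the matrix $Z=\partial_t\cT(x,y)-V(x)\cT(x,y)+\cT(x,y)V(y)$ solves $\partial_xZ=UZ+\cF\cT$ and vanishes at $x=y$. This gives \eqref{Mt}. Since $\cT(y,x)\cT(x+2\pi,y)=\cM(y)$, taking the trace gives \eqref{trace}. The last assertion follows by approximation.
\end{proof}

In the next two lemmas, $z=i\kappa$ with $\kappa\ge1$. When $\sigma=-1$ we also assume $\kappa\ge8\|u(t)\|^2$ for all $t$.

\begin{lmm}\label{lric}
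The equation
\begin{equation}\label{ric}
\partial_x\phi=\bar u-2\kappa\phi-\sigma u\phi^2
\end{equation}
has a periodic solution with $|\phi|<1$, which is smooth in $(t,x)$. With $p=u\phi$, it satisfies
\begin{equation}\label{phib}
|\phi|^2\le\frac{k_\kappa*|u|^2}{\kappa^2},\quad\ \|\phi\|\le\frac{\|u\|}\kappa,\quad\ \|\phi\|_\infty\le2\|u\|,\quad\ \int_{\Tu}\re p\ge\kappa\|\phi\|^2 .
\end{equation}
Moreover $W=(1-\sigma|\phi|^2)^{-1}$ satisfies $2W-1\ge1/4$ and $\|W\|\le C(1+\|u\|/\kappa)$.
\end{lmm}
\begin{proof}
Every solution of \eqref{ric} obeys
$$(|\phi|^2)'=2(1-\sigma|\phi|^2)\re p-4\kappa|\phi|^2.$$
Set $Y=|\phi|^2W$, so that $W=1+\sigma Y$. As long as $|\phi|<1$,
\begin{equation}\label{logW}
\sigma(\log W)'=2\re p-4\kappa Y .
\end{equation}
Multiply by $W$ and use $2W\re p\le|u|^2/2\kappa+2\kappa|\phi|^2W^2$. Since $W\ge1/2$, we get
\begin{equation}\label{Y}
Y'+\kappa Y\le Y'+2\kappa|\phi|^2W^2\le\frac{|u|^2}{2\kappa}.
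\end{equation}

If $\sigma=1$, then $(|\phi|^2)'=-4\kappa$ on the unit circle, so the period map sends the closed unit disc into its interior. If $\sigma=-1$ and $Y(0)\le1/4$, then \eqref{Y} gives $Y(x)\le\frac14e^{-\kappa x}+\frac1{16}$ on $[0,2\pi]$. The solution thus stays in the region $Y<1/2$, that is $|\phi|<1$, and the period map sends the disc $\{Y\le1/4\}$ into its interior. In both cases this holomorphic map has a unique fixed point in the disc, and it is attracting. The implicit function theorem gives smoothness in $t$.

For the periodic solution, \eqref{Y} gives $|\phi|^2\le2Y\le\kappa^{-2}k_\kappa*|u|^2$, whence the first three bounds in \eqref{phib}. The fourth follows by integrating \eqref{logW}. Integrating \eqref{Y} gives $\|\phi W\|\le\|u\|/2\kappa$, and $W\le1+|\phi|W$. Finally $W\ge1$ if $\sigma=1$, and $W\ge11/16$ if $\sigma=-1$.
\end{proof}

\begin{lmm}\label{lbal}
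Let $Q=2|u|^2-\sigma\re p^2$. Then $|u|^2\le Q\le3|u|^2$ and
\begin{equation}\label{bal}
\partial_t\im p+\partial_x\big(Q-\partial_x\re p-4\kappa\re p\big)=\mathcal R,
\end{equation}
where
$$\|\mathcal R\|_1\le C\frac{\|u\|}{\sqrt\kappa}\Big(1+\frac{\|u\|}\kappa\Big)\|f\|.$$
\end{lmm}
\begin{proof}
The bounds on $Q$ follow from $|p|\le|u|$. Let $\Psi=(1,\sigma\phi)^T$ and $e_2=(0,1)^T$. Equation \eqref{ric} means that
\begin{equation}\label{Psi}
\partial_x\Psi=(U-\mu)\Psi,\qquad\mu=\kappa+\sigma p .
\end{equation}
Define $\nu=(V\Psi)_1$, and define the periodic function $r$ by $\partial_t\Psi=(V-\nu)\Psi+\sigma re_2$. Equating the mixed derivatives of $\Psi$ and using \eqref{zc}, we find
$$(\partial_t\mu-\partial_x\nu)\Psi+\sigma(\partial_xr)e_2=\cF\Psi+\sigma r(U-\mu)e_2 .$$
The two components give
\begin{align}
\partial_t\mu-\partial_x\nu&=\sigma(h\phi+ur),\label{c1}\\
\partial_xr+2(\kappa+\sigma p)r&=\bar h-\sigma h\phi^2.\label{c2}
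\end{align}
Now $\nu=2i\kappa^2+i\sigma(-|u|^2+2\kappa p+\phi\,\partial_xu)$, and by \eqref{ric},
$$\phi\,\partial_xu=\partial_xp-|u|^2+2\kappa p+\sigma p^2 .$$
Hence \eqref{c1} reads
$$\partial_tp=i\partial_x\big(\partial_xp+4\kappa p+\sigma p^2-2|u|^2\big)+h\phi+ur .$$
Its imaginary part is \eqref{bal}, with $\mathcal R=\im(h\phi+ur)$.

We have $\|h\phi\|_1\le\|f\|\|u\|/\kappa$. To estimate $r$, note that \eqref{logW} can be written $2\kappa+2\sigma\re p=(\log W)'+2\kappa(2W-1)$. So \eqref{c2} implies, almost everywhere,
$$(W|r|)'+\frac\kappa2W|r|\le2W|h| .$$
Therefore $W|r|\le4\kappa^{-1}k_{\kappa/2}*(W|h|)$. The periodization of $k_{\kappa/2}$ has $L^2$ norm at most $C\sqrt\kappa$, so $\|r\|\le C\kappa^{-1/2}\|W\|\|f\|$. Lemma \ref{lric} concludes the proof.
\end{proof}

\section{Propagation of mass}\label{smass}
In this section and the next, $u$ is a smooth solution of \eqref{nls}, $T\le1$ and $|E|>0$. We write
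$$m=\max_{[0,T]}\|u(t)\|,\qquad F=\|f\|_{L^1([0,T],L^2)},\qquad\cO=\|u\|_{L^2([0,T]\times E)} .$$
Let $I_1=[T/5,4T/5]$ and $I_2=[2T/5,3T/5]$. For an interval $J\subset\Tu$, let
$$\cO_J=\Big(\frac1{|J|}\int_{I_1}\int_J|u|^2\,dx\,dt\Big)^{1/2}.$$
We call $\kappa$ \emph{admissible} if $\kappa\ge1/T$ and, when $\sigma=-1$, also $\kappa\ge8m^2$.

Take $\chi\in C_0^\infty(]0,T[)$ with $0\le\chi\le1$ and $|\chi'|\le C/T$. For admissible $\kappa$, define the functions of $x$
$$G=\int\chi|u|^2dt,\qquad P=\int\chi\re p\,dt,\qquad\cJ=\int\chi Q\,dt-P'-4\kappa P .$$
By \eqref{bal}, $\cJ'=\int(\chi'\im p+\chi\mathcal R)\,dt$. Hence the oscillation of $\cJ$ on $\Tu$ satisfies
\begin{equation}\label{osc}
\osc\cJ\le\frac{Cm}T\int_{\supp\chi}\|\phi\|\,dt+C\frac m{\sqrt\kappa}\Big(1+\frac m\kappa\Big)F .
\end{equation}

\begin{prpstn}\label{pmult}
Let $\kappa$ be admissible and assume $\min_{[0,T]}\|u(t)\|\ge m/2$. For every interval $J$,
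$$Tm^2\le C\cO_J^2+C_J\,\kappa m\int_{I_2}\|\phi\|\,dt+C\frac m{\sqrt\kappa}\Big(1+\frac m\kappa\Big)F,$$
where $C_J\ge1$ depends only on $|J|$.
\end{prpstn}
\begin{proof}
Choose $\chi$ supported in $I_2$ with $\int\chi\ge T/10$. Choose $\zeta\in C_0^\infty(J)$ with $0\le\zeta\le2/|J|$ and $\int\zeta=1$. Then
$$\frac1{2\pi}\int_{\Tu}\cJ\ge cTm^2-\kappa\|P\|_1,\qquad\int\zeta\cJ\le6\,\cO_J^2+C_J\kappa\|P\|_1 .$$
The two left-hand sides differ by at most $\osc\cJ$. It remains to use \eqref{osc}, $1/T\le\kappa$ and $\|P\|_1\le m\int_{I_2}\|\phi\|\,dt$.
\end{proof}

The next proposition says that the mass cannot concentrate on a small part of an interval.

\begin{prpstn}\label{pA1}
There are absolute constants $\theta,\eps_0>0$ with the following property. Let $\kappa_0\ge m$ be admissible and assume $F\le T\sqrt{\kappa_0}\,m$. If $|J\setminus E|\le\eps|J|$ with $\eps\le\eps_0$, then
$$\cO_J^2\le\frac2{|J|}\cO^2+C\eps^\theta B,\qquad B=T\min(\kappa_0m^2,\kappa_0^2).$$
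\end{prpstn}
\begin{proof}
We may assume $m>0$. Note that $B\ge Tm^2$. Choose $\chi=1$ on $I_1$. For $\kappa\ge\kappa_0$, \eqref{osc} and \eqref{phib} give $\osc\cJ\le CTm^2$. Since $\int P\ge0$, the mean of $\cJ$ is at most $Tm^2$. Thus, at every point,
\begin{equation}\label{star}
G\le CTm^2+P'+4\kappa P\qquad(\kappa\ge\kappa_0).
\end{equation}

Let $\Gamma$ be the largest average of $G$ over an interval of length $1/\kappa_0$. Clearly $\Gamma\le\kappa_0Tm^2$. Take $\kappa=\kappa_0$ in \eqref{star} and test it against a bump function of width comparable to $1/\kappa_0$. Since $|\phi|<1$, we have $|P|\le\sqrt{TG}$, and we obtain $\Gamma\le CTm^2+C\kappa_0\sqrt{T\Gamma}$. So $\Gamma\le CT\kappa_0^2$. Altogether $\Gamma\le CB$, and consequently
\begin{equation}\label{coarse}
k_\mu*G\le(1+\mu/\kappa_0)\Gamma\le CB\qquad(0<\mu\le4\kappa_0).
\end{equation}

Let $G^*=\sup_{\mu>0}k_\mu*G$, which is finite since $u$ is smooth. Convolve \eqref{star} with $k_{4\kappa}$, and use the Cauchy--Schwarz inequality in time with the first bound in \eqref{phib}. For $\kappa\ge\kappa_0$, this gives
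$$k_{4\kappa}*G\le CTm^2+4\kappa P\le CTm^2+4\sqrt{G\cdot(k_\kappa*G)} .$$
With \eqref{coarse}, we get $G^*\le CB+4\sqrt{GG^*}$, and so $G^*\le C(G+B)$.

The average of $G$ over $[x-\ell,x]$ is at most $e\,(k_{1/\ell}*G)(x)$. Averages over $[x,x+\ell]$ are treated by applying the same argument to $u(t,-x)$. Hence the Hardy--Littlewood maximal function of $w=G+B$ is at most $Cw$. In other words, $w$ is an $A_1$ weight with an absolute constant. By the reverse H\"older inequality \cite{CF}, there are absolute constants $C,\theta>0$ such that
$$\int_Sw\le C\Big(\frac{|S|}{|J|}\Big)^\theta\int_Jw\qquad\text{for every measurable }S\subset J .$$
Taking $S=J\setminus E$ gives $\int_JG\le\cO^2+C\eps^\theta\big(\int_JG+B|J|\big)$. We choose $\eps_0$ so that $C\eps_0^\theta\le1/2$.
\end{proof}

These two propositions suffice for large defocusing solutions.

\begin{prpstn}\label{plarge}
Let $\sigma=1$. There is $C_E\ge1$ such that every $L^2$ solution of \eqref{nls} with $m>C_E/T$ and $\min_{[0,T]}\|u(t)\|>m/2$ satisfies
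\begin{equation}\label{large}
Tm^2\le C_E\big(\cO^2+\sqrt m\,F\big).
\end{equation}
\end{prpstn}
\begin{proof}
By approximation we may take $u$ smooth. We may also assume $F\le Tm^{3/2}$, since otherwise there is nothing to prove. Proposition \ref{pA1} then applies with $\kappa_0=m$ and $B=Tm^2$. Fix a small absolute $\eps$ and, by the Lebesgue density theorem, an interval $J$ with $|J\setminus E|\le\eps|J|$. The first term on the right in Proposition \ref{pmult} is then at most $C|J|^{-1}\cO^2+Tm^2/4$.

Apply that proposition with $\kappa=m/4C_J$, which is admissible if $C_E\ge4C_J$. Since $|\phi|<1$, we have $\int_{I_2}\|\phi\|\,dt\le T$, so the second term is at most $Tm^2/4$. The third is bounded by $\sqrt m\,F$ times a constant depending on $J$.
\end{proof}

\begin{rmrk}
The source enters \eqref{large} at a lower order than in \eqref{mass}. For instance, if $f$ is the product of $u$ with a bounded real potential depending on $(t,x)$, the last term is $O(Tm^{3/2})$ and is absorbed for large $m$.
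\end{rmrk}

\section{Propagation of smallness}\label{ssmall}
By \eqref{phib} we always have $\kappa\|\phi\|\le m$. To use Proposition \ref{pmult} for solutions that are not large, we need to gain a small factor in this bound.

\begin{prpstn}\label{psmall}
There are absolute constants $C,N_0$ with the following property. Let $\kappa\ge m$ be admissible, $N\ge N_0$, and let $J$ be an interval with $|J\cap E|\ge|J|/2$. If
\begin{equation}\label{hyp}
\cO_J+|J|^{-3/2}\cO+F\le e^{-N^2\kappa}m,
\end{equation}
then $\displaystyle\kappa\int_{I_2}\|\phi\|\,dt\le\frac{CTm}N$.
\end{prpstn}
\begin{proof}
By translation, $J=[0,\ell]$. Set $\Lambda=N\kappa$, so that $m\le\Lambda$ and $T\Lambda\ge N$. By \eqref{growth}, for $|z|\le\Lambda$ all transfer matrices over at most one period are bounded by $e^{C\Lambda}$, and $|\cM_{21}|\le e^{C\Lambda}m$.

\medskip
\emph{Step 1: an approximate differential equation.} Let $\xi(x)=|E\cap[0,x]|$. Let $\eta$ be the multiple of $\min(\xi,\xi(\ell)-\xi)\mathbf 1_J$ with integral one. As $0\le\xi'\le1$, the integral of this minimum over $J$ is at least $\xi(\ell)^2/4\ge\ell^2/16$. Thus $\eta$ is Lipschitz, supported in $J$, and
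$$0\le\eta\le C\ell^{-1},\qquad|\eta'|\le C\ell^{-2}\mathbf 1_{E\cap J} .$$
Consider the entire function
$$\beta(t,z)=\int\eta(x)e^{-2izx}\cM_{21}(t,x,z)\,dx .$$
With $D=\cM_{11}-\cM_{22}$, Lemma \ref{lmono} gives
\begin{gather}
\partial_x\big(e^{-2izx}\cM_{21}\big)=\sigma e^{-2izx}\bar uD,\qquad\partial_xD=2(u\cM_{21}-\sigma\bar u\cM_{12}),\label{Mx}\\
\partial_t\cM_{21}=(4iz^2+2i\sigma|u|^2)\cM_{21}+\sigma(2z\bar u-i\partial_x\bar u)D+O(e^{C\Lambda}\|f\|).\notag
\end{gather}
We integrate by parts the term containing $\partial_x\bar u$. For $|z|\le\Lambda$, we obtain
$$|\partial_t\beta-4iz^2\beta|\le e^{C\Lambda}\Big(\int\big(\eta|u|+\eta|u|^2+|\eta'||u|\big)dx+\|f\|\Big).$$
By \eqref{hyp}, and since $\cO_J^2\le\Lambda\cO_J$,
\begin{equation}\label{ode}
\int_{I_1}|\partial_t\beta-4iz^2\beta|\,dt\le e^{(C-N)\Lambda}m .
\end{equation}

\medskip
\emph{Step 2: smallness on a disc.} Let $t\in I_2$ and $|z|=\Lambda$. We solve the equation for $\beta$ from time $T/5$ if $\im z^2\ge0$, and from time $4T/5$ otherwise. By \eqref{ode},
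$$|\beta(t,z)|\le e^{C\Lambda}m\Big(e^{-\frac45T|\im z^2|}+e^{-N\Lambda}\Big).$$
On two thirds of the circle we have $|\im z^2|\ge\Lambda^2/2$, hence $|\beta|\le e^{(C-2N/5)\Lambda}m$. These arcs have harmonic measure at least $2/9$ from any point of $\{|z|\le\Lambda/2\}$. Since $\log|\beta|$ is subharmonic,
$$|\beta(t,z)|\le e^{(C-N/12)\Lambda}m\qquad(|z|\le\Lambda/2).$$

Call $t\in I_2$ \emph{good} if $\ell^{-1}\int_J|u(t)|^2\le e^{-N\Lambda}m^2$. By \eqref{hyp}, the other times have measure at most $e^{-N\Lambda}\le T/N$. Their contribution to $\kappa\int_{I_2}\|\phi\|\,dt$ is at most $Tm/N$. From now on, fix a good time. By \eqref{Mx},
$$|\cM_{21}(t,0,z)-\beta(t,z)|\le e^{(C-N/2)\Lambda}m .$$
For $N_0$ large, using \eqref{sym}, we conclude that at $x=0$
\begin{equation}\label{offdiag}
|\cM_{21}|,\ |\cM_{12}|\le\delta m\quad\text{for }|z|\le\Lambda/2,\qquad\delta=e^{-\Lambda}.
\end{equation}
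We also have $\delta m\le1/8$ and $\delta m^2\le1/8$.

\medskip
\emph{Step 3: return to the Riccati equation.} Let $A(z)=e^{2\pi iz}\cM_{11}(t,0,z)$. Since $\cM_{11}\cM_{22}=1+\cM_{12}\cM_{21}$, the function $A$ has no zero in $\{|z|\le\Lambda/2\}$. So $H=\sigma\log|A|$ is harmonic there. By \eqref{monot}, $H\ge0$ on the upper half-disc, and $|A|^2=1+\sigma|\cM_{21}|^2$ on the real axis. In particular $H\le\delta^2m^2$ on the real diameter.

For $\kappa\le y\le\Lambda/2$, let $\phi_y$ and $p_y$ be given by Lemma \ref{lric} with $y$ in place of $\kappa$, and set $\Pi(y)=\int_{\Tu}\re p_y$. Then $0\le\Pi(y)\le m^2/y$, and this is at most $1/8$ if $\sigma=-1$. By \eqref{Psi}, the vector $(1,\sigma\phi_y(0))^T$ is an eigenvector of $\cM(t,0,iy)$ with eigenvalue $\exp(2\pi y+\sigma\int p_y)$. Its first component, \eqref{offdiag} and $|\phi_y(0)|\le2m$ give
$$\Big|\exp\Big(\sigma\int_{\Tu}p_y\Big)-A(iy)\Big|\le2\delta m^2 .$$
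The exponential has modulus at least $e^{-1/8}$. Therefore
\begin{equation}\label{HPi}
|H(iy)-\Pi(y)|\le C\delta m^2 .
\end{equation}

In the upper half-disc, write $H=H_1+H_2$, where $H_1$ and $H_2$ are the Poisson integrals of the values of $H$ on the diameter and on the half-circle. Then $0\le H_1\le\delta^2m^2$. By odd reflection, with $\zeta=\frac\Lambda2e^{i\vartheta}$,
$$H_2(iy)=\frac1{2\pi}\int_0^\pi\frac{4y\,(\Lambda^2/4-y^2)\im\zeta}{|\zeta-iy|^2\,|\bar\zeta-iy|^2}\,H(\zeta)\,d\vartheta .$$
So the values of $H_2(iy)/y$ for $0<y\le\Lambda/4$ are comparable, with an absolute constant. Using \eqref{HPi} at $y=\Lambda/4$, we get
$$H(i\kappa)\le\delta^2m^2+C\frac\kappa\Lambda H(i\Lambda/4)\le\frac{C\kappa m^2}{\Lambda^2}.$$
Finally, \eqref{phib} and \eqref{HPi} at $y=\kappa$ give $\kappa\|\phi\|^2\le\Pi(\kappa)\le C\kappa m^2/\Lambda^2$. Thus $\kappa\|\phi\|\le Cm/N$ at every good time.
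\end{proof}

\section{Observability}
\begin{proof}[Proof of Theorem \ref{thobs}, (i) and (ii)]
By approximation it is enough to consider smooth solutions. First let $R<\infty$ and $0<m\le R$. Set
$$\kappa=\frac1T+R\quad\text{if }\sigma=1,\qquad\kappa=\frac1T+R+8R^2\quad\text{if }\sigma=-1 .$$
Suppose that $\cO+F\le\tau m$, with $\tau\le T/4$. We show that this is impossible for a suitable $\tau=\tau(E,T,R)$, which gives $K\le1/\tau$.

Since $\|u(t)\|\ge m-F$, Proposition \ref{pmult} gives, for every interval $J_1$,
\begin{equation}\label{contra}
Tm^2\le C\cO_{J_1}^2+C_{J_1}\kappa m\int_{I_2}\|\phi\|\,dt+C\tau m^2 .
\end{equation}
By Proposition \ref{pA1} with $\kappa_0=\kappa$, we have
$$\cO_J^2\le\Big(\frac{2\tau^2}{|J|}+C\eps^\theta T\kappa\Big)m^2\qquad\text{if }|J\setminus E|\le\eps|J|,\ \eps\le\eps_0 .$$
The Lebesgue density theorem then has the following consequence. For every $\delta>0$ there is an interval $J$, with $|J\cap E|\ge|J|/2$, such that for all small enough $\tau$
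\begin{equation}\label{choice}
\cO_J+|J|^{-3/2}\cO+F\le\delta m .
\end{equation}
Both $J$ and the threshold on $\tau$ depend only on $\delta,E,T,R$.

Choose $J_1$ by \eqref{choice} so that the first term on the right of \eqref{contra} is at most $Tm^2/4$. Next choose $N\ge N_0$ with $CC_{J_1}/N\le1/4$, where $C$ is the constant of Proposition \ref{psmall}. Then choose $J_2$ by \eqref{choice} with $\delta=e^{-N^2\kappa}$. By Proposition \ref{psmall}, the second term is at most $Tm^2/4$. For small $\tau$, so is the third. This is a contradiction, so $K(E,T,R)<\infty$.

If $E$ contains an interval $J$, take $J_1=J_2=J$ and use simply $\cO_J\le|J|^{-1/2}\cO$. Then $N$ depends only on $E$. Since $e^{-\kappa}\le T$, all the conditions are met by $\tau=c_Ee^{-N^2\kappa}$. Hence
\begin{equation}\label{Kexp}
K(E,T,R)\le e^{C\kappa},
\end{equation}
with $C$ depending only on $E$. This proves (ii) for $\sigma=-1$.

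Now let $\sigma=1$ and $R=\infty$. Solutions with $m\le C_E/T$ are covered by the above, with $\kappa=(1+C_E)/T$. Let $m>C_E/T$. If $F\ge m/2$, then \eqref{obs} holds with $K=2$. Otherwise Proposition \ref{plarge} applies. As $\sqrt m\le m\sqrt T$, it gives $Tm^2\le C_E(\cO^2+\sqrt T\,mF)$, and so
$$m\le CT^{-1/2}(\cO+F).$$
This proves the remaining assertions of (i) and (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thobs}, (iii)]
We may assume $E\cap[-3d,3d]=\emptyset$, with $0<3d<\pi$. The function
$$v(t,x)=\Big(1+\frac{it}T\Big)^{-1/2}\sum_{n\in\Z}\exp\Big(-\frac{(x-2\pi n)^2}{4(T+it)}\Big)$$
solves the free equation. It satisfies $\|v(0)\|\ge cT^{1/4}$, and $|v|\le Ce^{-d^2/T}$ on $[0,T]\times E$. The solution of \eqref{nls} with $f=0$ and initial value $\alpha v(0)$ is $\alpha v+O(\alpha^3)$ in $C([0,T],L^2)$. Letting $\alpha\to0$, we get $K\ge ce^{c/T}$ for both signs and every $R>0$.

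For $\sigma=-1$ and $R$ large, Proposition \ref{psol} below, with $a=0$ and $4\kappa=R^2$, gives a solution with $1\le m\le R$ and $\cO\le Ce^{-dR^2/16}$. Hence $K\ge ce^{cR^2}$. Since $K\ge1$ in any case, this holds for all $R$ after decreasing $c$. We take the geometric mean of the two lower bounds.
\end{proof}

\section{Stabilization}
Fix $a_0>0$ such that $E=\{|a|\ge a_0\}$ has positive measure. If $a^2$ is bounded below on an interval, we choose $a_0$ so that $E$ contains this interval, up to a null set. A solution of \eqref{damped} solves \eqref{nls} with $f=g-ia^2u$.

\begin{proof}[Proof of Theorem \ref{thdef}]
On $[0,1]$, let $\mathcal D^2=\int_0^1\|au\|^2dt$ and $\mathcal G=\int_0^1\|g\|\,dt$. By Theorem \ref{thobs}, there is $K\ge2$, depending only on $a$, such that $m\le K(\mathcal D+\mathcal G)$. Hence $2\mathcal D^2\ge K^{-2}\|u_0\|^2-2\mathcal G^2$. By \eqref{mass} we also have $m\le\|u_0\|+\mathcal G$, and then, with $q=\sqrt{1-K^{-2}}$,
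$$\|u(1)\|^2\le\|u_0\|^2-2\mathcal D^2+2m\mathcal G\le\big(q\|u_0\|+4\mathcal G\big)^2 .$$
We iterate this inequality on the intervals $[n,n+1]$. Between integer times we use $\|u(t)\|\le\|u(n)\|+\int_n^t\|g\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thfoc}, (i)]
The norm is nonincreasing, so the same computation applies on each $[n,n+1]$, with $\mathcal G=0$ and $K=C\,K(E,1,R_0)$. It gives $\|u(t)\|\le2e^{-t/2K^2}\|u_0\|$. We conclude by Theorem \ref{thobs}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thuniv}]
The feedback is Lipschitz on bounded sets of $L^2$ and decreases the norm. So the fixed point argument of \cite[Theorem 2.1]{L} gives unique global solutions. Write $\alpha(t)=1+\|u(t)\|^{1/2}$.

We claim that there are $L$ and $M_0$ such that, if $m=\|u(t_0)\|\ge M_0$ and $T=Lm^{-1/2}$, then $\|u(t_0+T)\|\le m/2$. Given $L$, take $M_0\geq1$ so large that $T\le1$ and $Tm>C_E$. If the claim fails, then $\alpha$ is comparable to $\sqrt m$ on $[t_0,t_0+T]$, while $\int\alpha\|au\|^2dt\le m^2/2$. On this interval, $f=-i\alpha a^2u$, and therefore
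$$\cO^2\le Cm^{3/2},\qquad F\le C(T\sqrt m)^{1/2}m=C\sqrt L\,m .$$
Proposition \ref{plarge} gives $Lm^{3/2}\le C(1+\sqrt L)m^{3/2}$, which is false for large $L$. The claim follows.

Summing over dyadic levels, the norm stays above any $\rho\ge M_0$ for a time at most $4L\rho^{-1/2}$. Hence $\|u(t)\|\le\max(M_0,16L^2t^{-2})$. For $t\ge1$ we then have $1\le\alpha(t)\le C$, and the proof of Theorem \ref{thdef} applies unchanged with $\alpha a^2$ in place of $a^2$.
\end{proof}

\section{Lifetime of solitons}\label{ssol}
Let $\sigma=-1$ and $g=0$. Assume that $a=0$ on $[-3d,3d]$, where $0<3d<\pi$. The case $a\equiv0$ is allowed. Here and in the Appendix, $\kappa$ is a large parameter, $\eps=e^{-\kappa d/4}$, and constants depend only on $d$ and $\|a\|_\infty$. Set
$$S_{X,\vartheta}(x)=2\kappa e^{i\vartheta}\sech\big(2\kappa(x-X)\big).$$
The function $e^{4i\kappa^2t}S_{X,\vartheta}$ solves the undamped equation on $\R$ and has mass $4\kappa$. We regard $S_{X,\vartheta}$ as an element of $L^2(\Tu)$ by restriction to $]-\pi,\pi]$. Theorem \ref{thfoc}(ii) follows from the next proposition with $4\kappa=R_0^2$.

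\begin{prpstn}\label{psol}
Let $\kappa$ be large and $u_0=S_{0,0}$. For every $t\in[0,\eps^{-1/2}]$, there are $X\in[-d,d]$ and $\vartheta\in\R$ such that the solution of \eqref{damped} satisfies $\|u(t)-S_{X,\vartheta}\|\le C\eps$.
\end{prpstn}
\begin{proof}
We begin with a short time estimate. There are $c,C_1>0$ such that, with $\tau=c\kappa^{-2}$, the assumptions $|X|\le d$ and $\|u(t_0)-S_{X,\vartheta}\|\le\eps$ imply
\begin{equation}\label{short}
\|u(t)-e^{4i\kappa^2(t-t_0)}S_{X,\vartheta}\|\le C_1\eps\qquad(t_0\le t\le t_0+\tau).
\end{equation}
Indeed, let $\chi_0\in C_0^\infty(]-3d,3d[)$ equal $1$ on $[-2d,2d]$. The function $\widetilde S=\chi_0e^{4i\kappa^2(t-t_0)}S_{X,\vartheta}$ solves \eqref{damped} up to an error of norm at most $\eps$. So $r=u-\widetilde S$ satisfies
$$|i\partial_tr+\partial_x^2r|\le C(\kappa^2|r|+|r|^3)+r_0,\qquad\|r_0(t)\|\le\eps .$$
On time intervals of length at most one, the free solution operator maps data in $L^2$ and sources in $L^1L^2+L^{4/3}_{t,x}$ boundedly into $C_tL^2\cap L^4_{t,x}$. This follows from the embedding $X^{0,3/8}\subset L^4$ of \cite{B} and its dual. The norm $\mathcal N$ of $r$ in this last space on $[t_0,t]$ thus satisfies $\mathcal N\le C(\eps+\kappa^2\tau\mathcal N+\mathcal N^3)$. A continuity argument gives \eqref{short}.

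Let $t_n=n\tau$. We prove by induction that, as long as $t_n\le\eps^{-1/2}$, there are $X_n,\vartheta_n$ with
\begin{equation}\label{induc}
\|u(t_n)-S_{X_n,\vartheta_n}\|\le\eps,\qquad|X_n|\le n\eps .
\end{equation}
Since $n\eps\le C\kappa^2\eps^{1/2}\le d$, this and \eqref{short} prove the proposition.

Assume \eqref{induc} up to rank $n$. By \eqref{short}, on $[0,t_{n+1}]$ the solution stays within $C_1\eps$ of a soliton centered in $[-d,d]$. Let
$$\hM(y)=\hT(y,y-2\pi)\big|_{z=i\kappa}=e^{-2\pi\kappa}\cM(y)\big|_{z=i\kappa},\qquad A(z)=\hT_{11}(\pi,-\pi).$$
The source $h=-a^2u$ is supported in $[3d,2\pi-3d]$, and $\|h\|_1\le C\eps$. By Lemma \ref{lA1}, the off-diagonal entries of $\hM$ are $O(\eps^2)$ on this interval. Hence \eqref{trace} gives
$$|\tr\hM(t)-\tr\hM(0)|\le C\eps^3t,$$
where the argument now denotes time. The same lemma shows that $A(i\kappa)=\tr\hM+O(\eps^3)$ at all these times, and that $A(i\kappa)=O(\eps^3)$ at time $0$. Therefore $|A(i\kappa)|\le C_2\eps^{5/2}$ at time $t_{n+1}$. Moreover $\|u(t_{n+1})\|^2\le\|u_0\|^2\le4\kappa$. Lemma \ref{lA2} now gives \eqref{induc} at rank $n+1$.
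\end{proof}

\appendix
\section{Appendix}
We prove the two facts about system \eqref{jost} used in Section \ref{ssol}, whose notation we keep. Let $v\in L^2(\Tu)$ satisfy $\|v-S\|\le C_1\eps$, where $S=S_{X,\vartheta}$ and $|X|\le d$. The quantities $\hT$, $\hM$ and $A$ refer to the potential $v$, and $\kappa$ is large.

\begin{lmm}\label{lA1}
For $\im z\ge0$,
\begin{equation}\label{Az}
\Big|A(z)-\frac{z-i\kappa}{z+i\kappa}\Big|\le C\big(\|v-S\|+\eps^3\big).
\end{equation}
For $y\in[3d,2\pi-3d]$,
$$|\hM_{12}(y)|+|\hM_{21}(y)|\le C\eps^2,\qquad|\hM_{22}(y)|\le C\eps^3 .$$
\end{lmm}
\begin{proof}
Since $\sigma=-1$, \eqref{monot} shows that $\hT(x,y)$ is a contraction for $x\ge y$ and $\im z\ge0$. By the Duhamel formula, the matrices $\hT(x,y)$ of two potentials differ by at most the distance of these potentials in $L^1(]y,x[)$. For the potential $S$, system \eqref{jost} has the explicit solution
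$$\psi=\frac1{z+i\kappa}\begin{pmatrix}z-i\kappa\tanh(2\kappa(x-X))\\-i\kappa e^{-i\vartheta}\sech(2\kappa(x-X))\end{pmatrix}.$$
Its values at $x=\pm\pi$ give \eqref{Az}.

Now let $z=i\kappa$ and write $\hM(y)=T_3T_2T_1$, where the factors correspond to $[y-2\pi,-2d]$, $[-2d,2d]$ and $[2d,y]$. The outer intervals have length at least $d$, and $v$ is $O(\eps)$ in $L^1$ on them. Comparing with the zero potential, we get $T_1,T_3=\operatorname{diag}(1,0)+O(\eps)$.

Next, $T_2=O(\eps)$. It suffices to check this for $v=S$. For the first column, we use $\psi(-2d)=(1,0)^T+O(\eps)$ and $\psi(2d)=O(\eps)$. The second column is already $O(\eps)$ after crossing $[-2d,-3d/2]$, where $S$ is $O(\eps)$, and its norm does not increase afterwards. Since the second row of $T_3$ and the second column of $T_1$ are $O(\eps)$, the bounds follow.
\end{proof}

\begin{lmm}\label{lA2}
Assume in addition that $\|v\|^2\le4\kappa$ and $|A(i\kappa)|\le C_2\eps^{5/2}$. Then there are $X',\vartheta'$ such that $\|v-S_{X',\vartheta'}\|\le\eps$ and $|X'-X|\le\eps$.
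\end{lmm}
\begin{proof}
In the variable $\zeta=(z-i\kappa)/(z+i\kappa)$, \eqref{Az} says that $A=\zeta+\mathcal E(\zeta)$, where $\mathcal E$ is holomorphic and $O(\eps)$ on the unit disc. So $-\mathcal E$ is a contraction of $\{|\zeta|\le1/2\}$ with constant at most $1/2$, and its fixed point satisfies $|\zeta|\le2|A(i\kappa)|$. Thus $A$ has a zero $z=\xi+i\nu$ with $|z-i\kappa|\le C\kappa\eps^{5/2}$.

For this $z$, let $\psi$ solve \eqref{jost} with $\psi(-\pi)=(1,0)^T$. Set
$$s=\frac{|\psi_2|^2-|\psi_1|^2}{|\psi|^2},\qquad q=\frac{\psi_1\bar\psi_2}{|\psi|^2},\qquad w=v+4\nu q .$$
Then $4|q|^2=1-s^2$, $s(-\pi)=-1$ and $s(\pi)=1$. From \eqref{jost} we compute
\begin{align*}
s'&=-4\re(v\bar q)-8\nu|q|^2=2\nu(1-s^2)-4\re(w\bar q),\\
q'&=sv+2\nu sq-2i\xi q=-2\nu sq+sw-2i\xi q .
\end{align*}
The first formula gives $|w|^2=|v|^2-2\nu s'$. Hence
$$\|w\|^2=\|v\|^2-4\nu\le4(\kappa-\nu)\le C\kappa\eps^{5/2}.$$
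With $\delta=\kappa\eps^{5/4}$, we therefore have
$$s'=2\kappa(1-s^2)+\rho_1,\qquad q'=-2\kappa sq+\rho_2,\qquad\|\rho_1\|_1+\|\rho_2\|_1\le C\delta .$$

Let $X'$ be a zero of $s$, so that $|q(X')|=1/2$. Set
$$s_0=\tanh(2\kappa(x-X')),\qquad q_0=q(X')\sech(2\kappa(x-X')).$$
Then
\begin{align*}
(s-s_0)'&=-2\kappa(s+s_0)(s-s_0)+\rho_1,\\
(q-q_0)'&=-2\kappa s_0(q-q_0)-2\kappa(s-s_0)q+\rho_2 .
\end{align*}
Since $s'\ge\rho_1$, we have $\operatorname{sign}(x-X')\,(s+s_0)\ge-C\delta$. The Gronwall lemma, applied from $X'$ in both directions, gives $|s-s_0|\le C\delta e^{C\kappa\delta}\le C\delta$, and then $|q-q_0|\le C\kappa\delta$. Now $-4\kappa q_0=S_{X',\vartheta'}$ for some $\vartheta'$, and $v=w-4\nu q$. So
$$\|v-S_{X',\vartheta'}\|\le C\kappa^3\eps^{5/4}\le\eps .$$
Finally $\|S_{X',\vartheta'}-S\|\le C\eps$. Comparing the moduli on $\{|x-X|\le1/\kappa\}$, we see that the square of this norm is at least $c\kappa\min(1,\kappa^2|X'-X|^2)$. Hence $|X'-X|\le C\kappa^{-3/2}\eps\le\eps$.
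\end{proof}

\begin{thebibliography}{99}
\bibitem{B} J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations, I. \emph{Geom. Funct. Anal.} 3 (1993), 107--156.
\bibitem{BZ} N. Burq and M. Zworski, Rough controls for Schr\"odinger operators on 2-tori. \emph{Ann. H. Lebesgue} 2 (2019), 331--347.
\bibitem{CF} R. Coifman and C. Fefferman, Weighted norm inequalities for maximal functions and singular integrals. \emph{Studia Math.} 51 (1974), 241--250.
\bibitem{DGL} B. Dehman, P. G\'erard and G. Lebeau, Stabilization and control for the nonlinear Schr\"odinger equation on a compact surface. \emph{Math. Z.} 254 (2006), 729--749.
\bibitem{FT} L. Faddeev and L. Takhtajan, \emph{Hamiltonian Methods in the Theory of Solitons}. Springer, 1987.
\bibitem{HKV} B. Harrop-Griffiths, R. Killip and M. Vi\c{s}an, Sharp well-posedness for the cubic NLS and mKdV in $H^s(\R)$. \emph{Forum Math. Pi} 12 (2024); arXiv:2003.05011.
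\bibitem{L} C. Laurent, Global controllability and stabilization for the nonlinear Schr\"odinger equation on an interval. \emph{ESAIM Control Optim. Calc. Var.} 16 (2010), 356--379; arXiv:0805.3937.
\bibitem{LM} K. Le Balc'h and J. Martin, Global stabilization of the cubic defocusing nonlinear Schr\"odinger equation on the torus. arXiv:2310.10805.
\bibitem{Lo} C. Loyola, Unique continuation and stabilization for nonlinear Schr\"odinger equations under the Geometric Control Condition. arXiv:2510.14632.
\bibitem{Mi} L. Miller, How violent are fast controls for Schr\"odinger and plate vibrations? \emph{Arch. Ration. Mech. Anal.} 172 (2004), 429--456.
\bibitem{MP} T. Mizumachi and D. Pelinovsky, B\"acklund transformation and $L^2$-stability of NLS solitons. \emph{Int. Math. Res. Not.} (2012), 2034--2067.
\bibitem{RZ} L. Rosier and B.-Y. Zhang, Local exact controllability and stabilizability of the nonlinear Schr\"odinger equation on a bounded interval. \emph{SIAM J. Control Optim.} 48 (2009), 972--992.
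\bibitem{TT} G. Tenenbaum and M. Tucsnak, New blow-up rates for fast controls of Schr\"odinger and heat equations. \emph{J. Differential Equations} 243 (2007), 70--100.
\bibitem{ZS} V. Zakharov and A. Shabat, Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media. \emph{Soviet Physics JETP} 34 (1972), 62--69.
\bibitem{Z} B.-Y. Zhang, Unique continuation properties of the nonlinear Schr\"odinger equation. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 127 (1997), 191--205.
\end{thebibliography}
\end{document}
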